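\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The Gaussian width conjecture for four-term arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_k$ be the polynomial that counts $k$-term arithmetic progressions in subsets of $\ZZ/N\ZZ$ or $\{1,\dots,N\}$. Bhattacharya, Ganguly, Shao, and Zhao conjectured that the set of gradients of $T_k/N$ has Gaussian width $\sqrt N(\log N)^{O(1)}$. We prove this for $k=4$, the first open case. The proof rests on a Khintchine-type inequality for the injective norm of random tensors of order three, and it applies to every $4$-uniform hypergraph of bounded codegree. For every $k$, we construct $\sigma$-nets for the gradients whose entropy is polynomial in $1/\sigma$ and $\log N$. We also disprove, for every $k\ge4$, the same authors' stronger conjecture that the gradients lie in the convex hull of quasipolynomially many bounded functions.
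\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega$ be $\ZZ/N\ZZ$ or $[N]:=\{1,\dots,N\}$, and for $f\colon\Omega\to\RR$ let
\[
T_k(f):=\sum_{a,b}f(a)f(a+b)\cdots f(a+(k-1)b)
\]
be the weighted number of $k$-term arithmetic progressions ($k$-APs) in $\Omega$. By the nonlinear large deviation theory of Chatterjee and Dembo~\cite{CD}, rare values of $T_k$ on a random set are governed by a mean-field variational problem, provided that the gradients of $T_k$ form a small set. Eldan~\cite{Eldan} showed that a natural measure of smallness is the \emph{Gaussian width}
\[
\GW(T_k/N):=\EE\sup_{f\colon\Omega\to\{0,1\}}\ip{\tfrac1N\nabla T_k(f),Z},
\]
where $Z$ is a standard Gaussian vector in $\RR^\Omega$. Its order lies between $\sqrt N$ and $N$. The gradients are sums of the \emph{dual functions} of higher order Fourier analysis, so the width also measures how well pure noise can correlate with a higher order structured function.

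Bhattacharya, Ganguly, Shao, and Zhao~\cite{BGSZ} bounded this width in order to find the upper tail large deviation rate for $k$-APs. They showed that $\GW(T_3/N)\asymp\sqrt{N\log N}$, that $\GW(T_4/N)\lesssim N^{3/4}(\log N)^{1/4}$, and that there is a power saving over the trivial bound for every $k$. They conjectured \cite[Conjecture 4.2]{BGSZ} that
\begin{equation}\label{eq:conj}
\GW(T_k/N)=\sqrt N(\log N)^{O(1)}\qquad\text{for every fixed }k\ge4.
\end{equation}
The upper tail problem was later settled by Harel, Mousset, and Samotij~\cite{HMS}, whose method does not involve the width. Progress towards \eqref{eq:conj} has come from the theory of locally decodable codes. Bri\"et and Gopi~\cite{BG} lowered the exponent of $N$ to $1-\frac{1}{2\lceil(k-1)/2\rceil}$, which is again $3/4$ when $k=4$. The near-cubic lower bound for three-query codes~\cite{AGKM} corresponds to the exponent $2/3$. For the related problem of Szemer\'edi's theorem with random differences, see \cite{BCS} and the recent work of Dahia~\cite{Dahia}. To our knowledge, no case of \eqref{eq:conj} was known.

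Our main result is that \eqref{eq:conj} holds for $k=4$:
\begin{equation}\label{eq:main}
\GW(T_4/N)\lesssim\sqrt N(\log N)^4.
\end{equation}
By the inequalities of Sudakov and Dudley, \eqref{eq:conj} says that the gradients have $\sigma$-nets in $L^2$ of entropy $\sigma^{-2}(\log N)^{O(1)}$, all the way down to $\sigma=N^{-1/2}$. The exponent $2$ has to be exact, so even an inverse theorem for the Gowers norms with unspecified polynomial bounds would not be enough. Our proof uses no inverse theorem. It needs only the fact that two terms of a progression essentially determine the others.

The idea is as follows. If two of the four functions in a $4$-AP count are fixed, then optimizing over the other two is an eigenvalue problem for a matrix $H$. The top eigenvectors can be read off from a power $H^r$, with $r$ polylogarithmic. We write all the entries of $H^r$ as quadratic forms in a single tensor power of the two fixed functions, with a second moment comparable to $\tr H^{2r}$. The matrix Khintchine inequality then shows that there are few possibilities for $H^r$, and hence for one of the optimizing functions. Once that function is known, what remains is a bilinear problem.

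Several earlier ideas enter here. Tensor powers were used to linearize such problems by Kerenidis and de Wolf~\cite{KdW} and by Bri\"et and Gopi~\cite{BG}. Simulating a matrix by averaging an interaction over many copies of a vector is reminiscent of the quantum algorithm of Lloyd, Mohseni, and Rebentrost~\cite{LMR}. The powers $H^r$ play the role of the long chains in Kothari and Manohar's lower bounds for three-query locally correctable codes~\cite{KM1,KM2}. Those chains need decoding identities that hold exactly or with small error. Here the correlation may be a negative power of $N$, and the main point is that we do not pay for it at each link of the chain.

We do not prove \eqref{eq:conj} for $k\ge5$. We do obtain two results for all $k$, both about the approach to \eqref{eq:conj} proposed in~\cite{BGSZ}. There it is conjectured that the gradients lie in the convex hull of $\exp((\log N)^{O(1)})$ bounded functions.
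\begin{itemize}
\item[(1)] An approximate version is true. Up to an error $\sigma$ in $L^2$, there are only $\exp((\sigma^{-1}\log N)^{O_k(1)})$ gradients.
\item[(2)] The exact version is false for every $k\ge4$. In particular, \eqref{eq:main} cannot be proved by that route.
\end{itemize}

\section{Statements of results}

\subsection{Notation}
We write $X\lesssim Y$ for $X=O(Y)$, with constants that may depend on $k$, and we assume that $N$ is large in terms of $k$. Vectors carry the Euclidean norm $\|\cdot\|$. For a matrix $M$, we write $\|M\|$ for the operator norm and $\|M\|_q$ for the Schatten $q$-norm, so that $\|M\|_2$ is the Hilbert--Schmidt norm. For a function on $\Omega$ we put $\|f\|_{L^2}:=N^{-1/2}\|f\|$. The Gaussian width of a bounded set $K\subset\RR^n$ is $\GW(K):=\EE\sup_{x\in K}\ip{x,Z}$. In the definition of $T_k$, the variables $a,b$ run over $\ZZ/N\ZZ$ or $\ZZ$, and in the second case $f$ is extended by zero outside $[N]$.

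\subsection{Gaussian width}

\begin{theorem}\label{thm:four}
Let $\Omega=[N]$ or $\ZZ/N\ZZ$. Then
\[
\GW\bigl(\{\nabla T_4(f)/N:\|f\|_{L^2}\le1\}\bigr)\lesssim\sqrt N(\log N)^4.
\]
In particular, $\sqrt N\lesssim\GW(T_4/N)\lesssim\sqrt N(\log N)^4$.
\end{theorem}

Call a four-linear form $\Lambda$ on $\RR^n$ \emph{pairwise bounded} if, whenever any two of its arguments are fixed to be unit vectors, the bilinear form in the other two has Hilbert--Schmidt norm at most $1$. We deduce Theorem~\ref{thm:four} from the following inequality, proved in Section~\ref{sec:tensor}.

\begin{theorem}\label{thm:tensor}
Let $n\ge2$, and let $\Lambda$ be a pairwise bounded four-linear form on $\RR^n$. Then
\[
\EE\sup_{\|x\|,\|y\|,\|z\|\le1}\Lambda(Z,x,y,z)\lesssim(\log n)^4.
\]
\end{theorem}

\begin{remark}
The left-hand side is the expected injective norm of a Gaussian series of tensors of order three. For $\Lambda$ coming from $4$-APs, flattening these tensors into matrices gives only $\sqrt{n\log n}$. See \cite{BGJLR} for the difficulties in extending matrix concentration inequalities to tensors.
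\end{remark}

\subsection{Nets and convex hulls}
In Section~\ref{sec:nets} we prove a polynomial entropy bound for progressions of every length.

\begin{theorem}\label{thm:nets}
Fix $k\ge3$. Let $\Omega=[N]$, or $\Omega=\ZZ/N\ZZ$ with $N$ prime. For every $0<\sigma\le1$ there is a set $S$ of functions on $\Omega$ with
\[
\log|S|\lesssim\sigma^{-2^k}(\log N)^{k-2}
\]
such that $\nabla T_k(f)/N$ is within $L^2$ distance $\sigma$ of $S$ for every $f\colon\Omega\to[-1,1]$.
\end{theorem}

\begin{remark}
Nets can also be built from nilsequences. Their size then depends on $\sigma$ through the bounds in the inverse theorem, which are quasipolynomial~\cite{LSS}. Theorem~\ref{thm:nets} is of interest when $\sigma$ is small, for instance a small negative power of $N$.
\end{remark}

The next result, proved in Section~\ref{sec:hull}, disproves \cite[Conjecture 4.8]{BGSZ}.

\begin{theorem}\label{thm:hull}
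There is a constant $c>0$ with the following property. Fix $k\ge4$ and $C\ge1$, and let $\Omega=[N]$ or $\ZZ/N\ZZ$ with $N$ sufficiently large. Let $S$ be a set of functions $\Omega\to[-C,C]$ whose convex hull contains $\nabla T_k(f)/N$ for every $f\colon\Omega\to\{0,1\}$. Then
\[
\log|S|\ge\exp\left(c\,\frac{(\log\log N)^2}{\log\log\log N}\right).
\]
\end{theorem}

\subsection{Applications}
Let $\Omega_p$ contain each element of $\Omega$ independently with probability $p$, write $T_4(\Omega_p)$ for the value of $T_4$ at its indicator function, and let $I_p(x):=x\log\frac xp+(1-x)\log\frac{1-x}{1-p}$. Together with a theorem of Augeri~\cite{Augeri}, Theorem~\ref{thm:four} gives a square-root error term in the mean-field approximation. It is uniform in $p$ and covers tilts of either sign.

\begin{corollary}\label{cor:mf}
For all $p\in(0,1)$ and $\beta\in\RR$,
\[
\log\EE e^{\beta T_4(\Omega_p)/N}=\sup_{f\colon\Omega\to[0,1]}\Bigl\{\frac{\beta}{N}T_4(f)-\sum_{a\in\Omega}I_p(f(a))\Bigr\}+O\bigl(|\beta|\sqrt N(\log N)^4\bigr).
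\]
\end{corollary}

Theorem~\ref{thm:tensor} also gives an exponential lower bound on the length of three-query locally correctable codes whose queries are pairwise spread out. The code need not be linear, and the advantage of the corrector may be small. The exponential bounds in \cite{KM1,KM2} do not assume the pairwise condition, but they require a linear code or a corrector with very small error.

\begin{corollary}\label{cor:lcc}
Let $\mathcal C\subset\{\pm1\}^n$ have minimum distance at least $\delta n$. Let $(i,a,b,c)$ be a random element of $[n]^4$ such that $i$ is uniform and each pair of coordinates takes each value with probability at most $\kappa/n^2$. Suppose that there are functions $D_{iabc}\colon\{\pm1\}^3\to[-1,1]$ with
\[
x_i\,\EE[D_{iabc}(x_a,x_b,x_c)\mid i]\ge\varepsilon>0\qquad\text{for all }x\in\mathcal C\text{ and }i\in[n].
\]
Then $\log|\mathcal C|\lesssim\kappa^2\varepsilon^{-2}\delta^{-1}(\log n)^8$.
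\end{corollary}

\section{Gaussian width of four-linear forms}\label{sec:tensor}

This section contains the proof of Theorem~\ref{thm:tensor}.

\subsection{Gaussian estimates}
We use three standard facts. The first two can be found in \cite[Chapter 7]{Ver}, and the third is \cite[Theorem 4.1.1]{Tropp}.
\begin{itemize}
\item (\emph{Small sets}) If $S$ is a finite set of vectors of norm at most $\rho$, then $\GW(S)\le\rho\sqrt{2\log|S|}$. The same bound holds with independent random signs in place of Gaussians.
\item (\emph{Sudakov's inequality}) Every $\varepsilon$-separated subset $S$ of $K$ has $\log|S|\lesssim\GW(K)^2/\varepsilon^2$. Hence $K$ contains an $\varepsilon$-net satisfying this bound.
\item (\emph{Matrix Khintchine inequality}) For real $d_1\times d_2$ matrices $X_j$,
\begin{equation}\label{eq:nck}
\EE\Bigl\|\sum_jZ_jX_j\Bigr\|\le\sqrt{2\log(d_1+d_2)}\,\max\Bigl\{\Bigl\|\sum_jX_jX_j^\T\Bigr\|,\Bigl\|\sum_jX_j^\T X_j\Bigr\|\Bigr\}^{1/2}.
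\end{equation}
\end{itemize}

We need a version of \eqref{eq:nck} in which the variance is only controlled at the vectors of interest. A similar reweighting appears in~\cite{HKM}.

\begin{lemma}\label{lem:weighted}
Let $(O_j)_{j\in J}$ be symmetric $D\times D$ matrices, and let $V>0$. Then the set
\[
\Bigl\{(\ip{\Psi,O_j\Psi})_{j\in J}:\|\Psi\|=1,\ \sum_j\|O_j\Psi\|^2\le V\Bigr\}\subset\RR^J
\]
has Gaussian width at most $2\sqrt{2V\log(2D)}$.
\end{lemma}

\begin{proof}
Put $R=(VI+\sum_jO_j^2)^{1/2}$ and $X_j=R^{-1}O_jR^{-1}$. Since $R^{-2}\preceq V^{-1}I$,
\[
\sum_jX_j^2\preceq V^{-1}R^{-1}\Bigl(\sum_jO_j^2\Bigr)R^{-1}\preceq V^{-1}I.
\]
For each admissible $\Psi$ we have $\|R\Psi\|^2\le2V$ and $\ip{\Psi,O_j\Psi}=\ip{R\Psi,X_jR\Psi}$. So the width is at most $2V\,\EE\|\sum_jZ_jX_j\|$, and \eqref{eq:nck} finishes the proof.
\end{proof}

\subsection{Matrix powers as quadratic forms}
Fix a pairwise bounded form $\Lambda$, and set $m=2n$. For $h,x\in\RR^n$, define the $n\times n$ matrix $M$ by $\ip{y,Mz}=\Lambda(h,x,y,z)$, and let
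\[
H(h,x):=\begin{pmatrix}0&M\\M^\T&0\end{pmatrix}.
\]
This is a symmetric $m\times m$ matrix that depends bilinearly on $(h,x)$. For unit vectors $h,x\in\RR^n$ and $v,w\in\RR^m$ we have
\begin{gather}
\sum_{a=1}^nH(e_a,x)^2\preceq I,\qquad\sum_{a=1}^nH(h,e_a)^2\preceq I,\label{eq:H1}\\
\sum_{a,b=1}^n\ip{v,H(e_a,e_b)w}^2\le1.\label{eq:H2}
\end{gather}
Indeed, at $v=(y,z)$ the quadratic form of the first matrix in \eqref{eq:H1} equals
\[
\|\Lambda(\cdot,x,y,\cdot)\|_2^2+\|\Lambda(\cdot,x,\cdot,z)\|_2^2\le\|y\|^2+\|z\|^2,
\]
and the second matrix is treated in the same way. If also $w=(y',z')$, then the square root of the sum in \eqref{eq:H2} is
\[
\|\Lambda(\cdot,\cdot,y,z')+\Lambda(\cdot,\cdot,y',z)\|_2\le\|y\|\|z'\|+\|y'\|\|z\|\le1.
\]
By \eqref{eq:H2} and Cauchy--Schwarz, $\|H(h,x)\|\le1$ for unit $h,x$.

The following lemma is the heart of the proof.

\begin{lemma}\label{lem:power}
Let $r,\ell\ge1$ be integers, and let $D=m^{r\ell}$. There are symmetric $D\times D$ matrices $(O_{ij})_{i,j\in[m]}$, depending only on $\Lambda$, $r$, and $\ell$, with the following property. For all unit $h,x$ there is a unit vector $\Psi\in\RR^D$ such that, with $H=H(h,x)$,
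\[
\ip{\Psi,O_{ij}\Psi}=(H^r)_{ij}\quad\text{for all }i,j,\qquad\text{and}\qquad\sum_{i,j}\|O_{ij}\Psi\|^2\le\Bigl(\|H\|_{2r}^2+\frac{m^{1/r}}{\ell}\Bigr)^r.
\]
\end{lemma}

\begin{proof}
\emph{The construction.} Let $E=\RR^n\oplus\RR^n$. Define a symmetric bilinear map $B$ from $E\times E$ to the symmetric $m\times m$ matrices by
\[
B\bigl((h_1,x_1),(h_2,x_2)\bigr)=H(h_1,x_2)+H(h_2,x_1).
\]
Let $W_{ij}$ be the symmetric operator on $E$ with $\ip{u,W_{ij}u'}=B(u,u')_{ij}$. Let $W_{ij}^{(s)}$ denote $W_{ij}$ acting on the $s$-th factor of $E^{\otimes\ell}$. Set
\[
A_{ij}=\frac1\ell\sum_{s=1}^\ell W_{ij}^{(s)},\qquad O_{ij}=\sum_{i_1,\dots,i_{r-1}\in[m]}A_{ii_1}\otimes A_{i_1i_2}\otimes\dots\otimes A_{i_{r-1}j}.
\]
Each $O_{ij}$ is a symmetric operator on $(E^{\otimes\ell})^{\otimes r}\cong\RR^D$. Given $h$ and $x$, put
\[
\psi=(h,x)/\sqrt2,\qquad\varphi=\psi^{\otimes\ell},\qquad\Psi=\varphi^{\otimes r}.
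\]
Then $B(\psi,\psi)=H$. Hence $\ip{\varphi,A_{ij}\varphi}=H_{ij}$ and $\ip{\Psi,O_{ij}\Psi}=(H^r)_{ij}$.

\emph{The second moment.} Extend $u_1=\psi$ to an orthonormal basis $u_1,\dots,u_m$ of $E$, and let $B_a=B(u_a,\psi)$, so that $B_1=H$. The sum $\sum_aB(u_a,\psi)^2$ is the same for every orthonormal basis $(u_a)$. Evaluating it in the standard basis and using \eqref{eq:H1}, we get
\begin{equation}\label{eq:unital}
\sum_{a=1}^mB_a^2=\frac12\sum_{a=1}^nH(e_a,x)^2+\frac12\sum_{a=1}^nH(h,e_a)^2\preceq I.
\end{equation}
For $a\ge2$, let $\varphi_{s,a}$ be obtained from $\varphi$ by replacing its $s$-th factor with $u_a$. These vectors, together with $\varphi$, are orthonormal, and
\[
A_{ij}\varphi=H_{ij}\varphi+\frac1\ell\sum_{s=1}^\ell\sum_{a\ge2}(B_a)_{ij}\varphi_{s,a}.
\]
Write this as $\sum_\alpha(C_\alpha)_{ij}\varphi_\alpha$, where the list $(C_\alpha)$ consists of $H$ and of $\ell$ copies of each $B_a/\ell$ with $a\ge2$. Then
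\[
O_{ij}\Psi=\sum_{\alpha_1,\dots,\alpha_r}(C_{\alpha_1}\cdots C_{\alpha_r})_{ij}\,\varphi_{\alpha_1}\otimes\dots\otimes\varphi_{\alpha_r}.
\]
By orthonormality,
\[
\sum_{i,j}\|O_{ij}\Psi\|^2=\sum_{\alpha_1,\dots,\alpha_r}\|C_{\alpha_1}\cdots C_{\alpha_r}\|_2^2=\tr\mathcal T^r(I),
\]
where
\[
\mathcal T(X):=\sum_\alpha C_\alpha XC_\alpha=HXH+\frac1\ell\Phi(X),\qquad\Phi(X):=\sum_{a\ge2}B_aXB_a.
\]

\emph{Estimating the trace.} We claim that $\|\Phi(X)\|_q\le\|X\|_q$ for $X\succeq0$ and $1\le q\le\infty$. Let $(v_i)$ and $(w_j)$ be orthonormal eigenbases of $\Phi(X)$ and $X$. The vector of eigenvalues of $\Phi(X)$ is the image of that of $X$ under the matrix with entries $\sum_{a\ge2}\ip{v_i,B_aw_j}^2$. By \eqref{eq:unital} and the symmetry of the $B_a$, this nonnegative matrix has all row sums and all column sums at most $1$. It is therefore a contraction on $\ell^q$, which proves the claim.

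Let $X_t=\mathcal T^t(I)\succeq0$, so that $\|X_0\|_\infty=1$. For $0\le t<r$, H\"older's inequality for Schatten norms gives
\[
\|HX_tH\|_{r/(t+1)}\le\|H\|_{2r}^2\|X_t\|_{r/t}
\]
and
\[
\|\Phi(X_t)\|_{r/(t+1)}\le m^{1/r}\|\Phi(X_t)\|_{r/t}\le m^{1/r}\|X_t\|_{r/t}.
\]
Thus $\|X_{t+1}\|_{r/(t+1)}\le(\|H\|_{2r}^2+m^{1/r}/\ell)\|X_t\|_{r/t}$. Since $\tr X_r=\|X_r\|_1$, the lemma follows by iteration.
\end{proof}

\subsection{A short list of approximate eigenvectors}
From now on let $L=\lceil\log_2m\rceil\ge2$.

\begin{proposition}\label{prop:list}
For every $0<\sigma\le1$ there is a set $U_\sigma$ of unit vectors in $\RR^m$, with $\log|U_\sigma|\lesssim\sigma^{-2}L^6$, such that the following holds. If $h,x$ are unit vectors and $H=H(h,x)$ satisfies $\|H\|\ge\sigma$, then $\|Hv\|\ge(1-1/L)\|H\|$ for some $v\in U_\sigma$.
\end{proposition}

\begin{proof}
Take $r=16L^2$, $\ell=\lceil2r/\sigma^2\rceil$, and $\eta=1/(4\sqrt L)$. If $\|H\|\ge\sigma$, then $m^{1/r}/\ell\le\sigma^2/r\le\|H\|_{2r}^2/r$. So Lemma~\ref{lem:power} gives
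\[
\sum_{i,j}\|O_{ij}\Psi\|^2\le(1+1/r)^r\|H\|_{2r}^{2r}\le e\|H^r\|_2^2.
\]
Sort these matrices $H$ according to the power of two $\rho$ for which $\rho\le\|H^r\|_2<2\rho$. Since $\sigma^r\le\|H^r\|_2\le\sqrt m$, there are $O(r\log(2/\sigma))$ classes. By Lemma~\ref{lem:weighted} with $V=4e\rho^2$, the powers $H^r$ from one class form a subset of $\RR^{m\times m}$ of Gaussian width $O(\rho\sqrt{\log(2D)})$. By Sudakov's inequality, this subset has an $\eta\rho$-net whose size has logarithm
\[
O(\eta^{-2}\log(2D))=O(L\cdot r\ell L)=O(\sigma^{-2}L^6).
\]
Let $U_\sigma$ consist of the normalized nonzero columns of all the matrices in all these nets. It has the required size.

Now fix $H$ with $\|H\|\ge\sigma$, and choose a net point $P$ with $\|H^r-P\|_2\le\eta\|H^r\|_2$. Let $Q=(I-H^2/\|H\|^2)^{1/2}$, so that $0\preceq Q\preceq I$. By the power mean inequality,
\[
\frac{\tr H^{2r+2}}{\tr H^{2r}}\ge\Bigl(\frac{\tr H^{2r}}m\Bigr)^{1/r}\ge m^{-1/r}\|H\|^2.
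\]
Hence $\|QH^r\|_2^2\le(1-m^{-1/r})\|H^r\|_2^2\le\eta^2\|H^r\|_2^2$, where we used $1-m^{-1/r}\le(\log m)/r\le\eta^2$. As $\|P\|_2\ge\frac12\|H^r\|_2$, it follows that
\[
\|QP\|_2\le2\eta\|H^r\|_2\le4\eta\|P\|_2=L^{-1/2}\|P\|_2.
\]
So some normalized nonzero column $v$ of $P$ satisfies $\|Qv\|^2\le1/L$. This means that $\|Hv\|^2\ge(1-1/L)\|H\|^2$, and the proposition follows.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:tensor}}
Define $\xi(x,v,w)\in\RR^n$ by $\ip{h,\xi(x,v,w)}=\ip{v,H(h,x)w}$. For a unit vector $v$, let
\[
K_v=\{\xi(x,v,w):\|x\|,\|w\|\le1\},\qquad\text{and let}\qquad K=\bigcup_{\|v\|=1}K_v.
\]
Then $K$ lies in the unit ball $\mathbb B$, and
\begin{equation}\label{eq:support}
\sup_{\xi\in K}\ip{h,\xi}=\max_{\|x\|=1}\|H(h,x)\|=\sup_{\|x\|,\|y\|,\|z\|\le1}\Lambda(h,x,y,z).
\end{equation}
We must show that $\GW(K)\lesssim L^4$.

\emph{One function fixed.} Fix $v$, and define matrices $X_a$ by $X_ax=H(e_a,x)v$. The $a$-th coordinate of $\xi(x,v,w)$ is $\ip{w,X_ax}$. By \eqref{eq:H1} and \eqref{eq:H2}, we have $\sum_aX_a^\T X_a\preceq I$ and $\sum_aX_aX_a^\T\preceq I$. So \eqref{eq:nck} gives $\GW(K_v)\lesssim\sqrt L$. By Sudakov's inequality, $K_v$ contains a $\sigma$-net of size $\exp(O(\sigma^{-2}L))$.

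\emph{Approximation at one scale.} Let $S_\sigma$ be the union of these $\sigma$-nets over $v\in U_\sigma$, together with $0$. Then
\begin{equation}\label{eq:size}
S_\sigma\subset K\qquad\text{and}\qquad\log|S_\sigma|\lesssim\sigma^{-2}L^6.
\end{equation}
We claim that every unit vector $h$ satisfies
\[
\sup_{\xi\in K}\ip{h,\xi}\le(1+2/L)\Bigl(\max_{s\in S_\sigma}\ip{h,s}+\sigma\Bigr).
\]
This is clear if the left-hand side is less than $\sigma$. Otherwise, choose $x$ attaining the maximum in \eqref{eq:support}, let $H=H(h,x)$, take $v\in U_\sigma$ from Proposition~\ref{prop:list}, and let $w=Hv/\|Hv\|$. Then $\ip{h,\xi(x,v,w)}\ge(1-1/L)\|H\|$, and $\xi(x,v,w)$ is within $\sigma$ of $S_\sigma$. Since $(1-1/L)^{-1}\le1+2/L$, the claim follows. A compact convex set is determined by its support function, so
\begin{equation}\label{eq:inclusion}
K\subset(1+2/L)\conv S_\sigma+2\sigma\mathbb B.
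\end{equation}

\emph{Summing over scales.} Let $\omega_j=\GW(S_{2^{-j}})$. By \eqref{eq:size}, $\omega_0\lesssim L^3$. Each $s\in S_{2^{-j-1}}$ lies in $K$. So by \eqref{eq:inclusion} it is the sum of an element of $(1+2/L)\conv S_{2^{-j}}$ and a vector of norm at most $2^{1-j}$. At most $|S_{2^{-j-1}}|$ such short vectors occur, and taking a convex hull does not change the width. Therefore
\[
\omega_{j+1}\le(1+2/L)\omega_j+2^{1-j}\sqrt{2\log|S_{2^{-j-1}}|}\le(1+2/L)\omega_j+O(L^3).
\]
As $(1+2/L)^L\le e^2$, we obtain $\omega_L\lesssim L^4$. Finally, \eqref{eq:inclusion} with $\sigma=2^{-L}$ gives
\[
\GW(K)\le2\omega_L+2^{1-L}\sqrt n\lesssim L^4.
\]
This proves Theorem~\ref{thm:tensor}. \qed

\section{Four-term progressions and other hypergraphs}

Here we deduce Theorem~\ref{thm:four} and the two corollaries. The link to Theorem~\ref{thm:tensor} is that weighted hypergraphs of small codegree give pairwise bounded forms.

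\begin{lemma}\label{lem:codegree}
Let $(w_e)$ be real weights indexed by $e=(e_0,\dots,e_3)\in[n]^4$. Suppose that $\sum_{e:\,e_i=s,\,e_j=t}|w_e|\le\Delta$ for all $i\ne j$ and all $s,t\in[n]$. Then the form $\Delta^{-1}\sum_ew_e\prod_{i=0}^3f_i(e_i)$ is pairwise bounded.
\end{lemma}

\begin{proof}
By symmetry it suffices to fix unit vectors $f_2,f_3$. By Cauchy--Schwarz,
\[
\sum_{s,t}\Bigl(\sum_{e:\,e_0=s,\,e_1=t}w_ef_2(e_2)f_3(e_3)\Bigr)^2\le\Delta\sum_e|w_e|f_2(e_2)^2f_3(e_3)^2\le\Delta^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $T_4(f_0,f_1,f_2,f_3)=\sum_{a,b}\prod_{i=0}^3f_i(a+ib)$. Prescribing two terms of a $4$-AP leaves at most three choices for $(a,b)$. So $\frac13T_4$ is pairwise bounded by Lemma~\ref{lem:codegree}, and it stays so if its arguments are permuted. We have
\[
\ip{\nabla T_4(f),Z}=T_4(Z,f,f,f)+T_4(f,Z,f,f)+T_4(f,f,Z,f)+T_4(f,f,f,Z).
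\]
By Theorem~\ref{thm:tensor}, the expected supremum of each term over $\|f\|\le\sqrt N$ is $O(N^{3/2}(\log N)^4)$. This gives the upper bound. For the lower bound, use only $f=0$ and $f=1$, and note that $\|\nabla T_4(1)\|\gtrsim N^{3/2}$.
\end{proof}

\begin{remark}
For $k\ge5$, each entry of the matrix analogous to $H$ is a product of three or more unknown functions. We do not know how to write it as $B(\psi,\psi)$ in a space of quasipolynomial dimension so that \eqref{eq:unital} holds. This is where the argument stops.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:mf}]
Augeri's theorem~\cite{Augeri}, written in $\{0,1\}$ coordinates, is as follows. If $F\colon\RR^N\to\RR$ is continuously differentiable and $Y$ is uniform on $\{0,1\}^N$, then
\[
\log\EE e^{F(Y)}\le\sup_{y\in[0,1]^N}\Bigl\{F(y)-\sum_aI_{1/2}(y_a)\Bigr\}+O\Bigl(\EE\sup_{y\in[0,1]^N}\ip{\nabla F(y),\epsilon}\Bigr),
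\]
where $\epsilon$ is a vector of independent random signs. Apply it to
\[
F(y)=\frac\beta NT_4(y)+\sum_a\bigl(y_a\log(2p)+(1-y_a)\log(2-2p)\bigr).
\]
The affine part turns the uniform measure into the law of $\Omega_p$, and $I_{1/2}$ into $I_p$, without changing the error term. Replacing signs by Gaussians costs a constant factor, so Theorem~\ref{thm:four} gives the upper bound.

For the lower bound, apply the Gibbs variational principle to the product measure with means $f(a)$. Only $O(N)$ progressions have a repeated term, so the expectation of $T_4$ under this measure is $T_4(f)+O(N)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lcc}]
Define $q(x)\in\RR^n$ by $q(x)_i=\EE[D_{iabc}(x_a,x_b,x_c)\mid i]$. Expand each $D_{iabc}$ into eight monomials, whose coefficients lie in $[-1,1]$. Then $\ip{Z,q(x)}/n$ is a sum of eight terms $\sum_ew_eZ_{e_0}f_1(e_1)f_2(e_2)f_3(e_3)$. In each of them, every $f_j$ is $x$ or the all-ones vector, and the weights satisfy the hypothesis of Lemma~\ref{lem:codegree} with $\Delta=\kappa/n^2$. Theorem~\ref{thm:tensor} gives $\GW(q(\mathcal C))\lesssim\kappa\sqrt n(\log n)^4$. For distinct $x,x'\in\mathcal C$ we have $\|q(x)-q(x')\|\ge2\varepsilon\sqrt{\delta n}$. Now apply Sudakov's inequality.
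\end{proof}

\section{Nets for progressions of any length}\label{sec:nets}

In this section we prove Theorem~\ref{thm:nets} by induction on the length, using a Maurey-type sampling of the diagonals of a matrix.

It suffices to treat $G=\ZZ/N\ZZ$ with $N$ prime. Indeed, if $[N]$ is embedded in $\ZZ/N'\ZZ$ for a prime $2N<N'\le4N$, then it acquires no new progressions, and the normalizations change by bounded factors.

For distinct nonzero $c_1,\dots,c_m\in G$, let $\mathcal D(c_1,\dots,c_m)$ be the set of functions
\[
F(y)=\EE_{z\in G}\prod_{i=1}^mf_i(y+c_iz),\qquad f_i\colon G\to[-1,1].
\]
Let $\mathcal E_m(\sigma)$ be the least number such that each of these sets contains a $\sigma$-net in $L^2$ of size at most $e^{\mathcal E_m(\sigma)}$. Since $\nabla T_k(f)/N$ is a sum of $k$ such functions with $m=k-1$, Theorem~\ref{thm:nets} follows from the next proposition.

\begin{proposition}
For $m\ge2$ and $0<\sigma\le1$, we have $\mathcal E_m(\sigma)\lesssim_m\sigma^{-(3\cdot2^{m-1}-4)}(\log N)^{m-1}$.
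\end{proposition}

\begin{proof}
If $m=2$, then $F(y)=\ip{f_1,X_yf_2}/N$ for certain permutation matrices $X_y$. By \eqref{eq:nck}, the width of $\mathcal D(c_1,c_2)$ is $O(\sqrt{N\log N})$. Sudakov's inequality then gives $\mathcal E_2(\sigma)\lesssim\sigma^{-2}\log N$.

Let $m\ge3$, and put $\tau=\sigma^2/100$. We have $F=Mf_m$, where $M$ is the $G\times G$ matrix given by
\[
M(y,y+c_mz)=\frac1N\prod_{i<m}f_i(y+c_iz).
\]
Note that $\|M\|_2\le1$. A direct computation shows that $MM^\T(y,y+s)=\phi_s(y)/N$, where
\[
\phi_s(y)=\EE_{z\in G}\prod_{i<m}f_i(y+c_iz)\,f_i\bigl(y+c_iz+(1-c_i/c_m)s\bigr).
\]
Thus $\phi_s\in\mathcal D(c_1,\dots,c_{m-1})$, and $MM^\T=\EE_{s\in G}\diag(\phi_s)\Pi_s$, where $\Pi_s$ is the permutation matrix with ones in the positions $(y,y+s)$.

Replace each $\phi_s$ by a nearest point $\phi'_s$ of a fixed $\tau$-net in $\mathcal D(c_1,\dots,c_{m-1})$. This changes the average by at most $\tau$ in Hilbert--Schmidt norm. The matrices $\diag(\phi'_s)\Pi_s$ have operator norm at most $1$. By symmetrization and \eqref{eq:nck}, their average over $R$ independent random values of $s$ differs from their full average by $O(\sqrt{(\log N)/R})$ in expected operator norm. So for a suitable $R=O(\tau^{-2}\log N)$, the matrix $MM^\T$ is within operator distance $2\tau$ of a matrix specified by $R$ pairs $(s,\phi'_s)$. We can therefore sort the matrices $M$ into at most $(Ne^{\mathcal E_{m-1}(\tau)})^R$ classes, with $\|MM^\T-M_0M_0^\T\|\le4\tau$ whenever $M$ and $M_0$ are in the same class.

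Fix one $M_0$ in each class, and let $P$ be the spectral projection of $M_0M_0^\T$ onto the eigenvalues greater than $\tau$. It has rank at most $1/\tau$, because $\tr M_0M_0^\T\le1$. Every $M$ in the class satisfies
\[
\|(I-P)M\|^2=\|(I-P)MM^\T(I-P)\|\le5\tau\le(\sigma/4)^2.
\]
So $F=Mf_m$ is within $L^2$ distance $\sigma/4$ of the $L^2$ unit ball of the range of $P$. That ball has a $\sigma/4$-net of size at most $(9/\sigma)^{1/\tau}$. We have now covered $\mathcal D(c_1,\dots,c_m)$ by balls of radius $\sigma/2$, and choosing a member of the set in each ball that meets it gives
\[
\mathcal E_m(\sigma)\lesssim\sigma^{-4}\log N\,\bigl(\log N+\mathcal E_{m-1}(\sigma^2/100)\bigr).
\]
The proposition follows by induction.
\end{proof}

\section{Convex hulls and matching vectors}\label{sec:hull}

Finally we prove Theorem~\ref{thm:hull}. We use the matching vector codes of Yekhanin~\cite{Yek} and Efremenko~\cite{Efr}. The idea of building complicated dual functions from such codes is due to Bri\"et and Labib~\cite{BL}, and it was carried over to the integers by Bri\"et and Green~\cite{BGr}. What we add is a decoding polynomial whose exponents fit the gradient of $T_4$.

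By a theorem of Grolmusz~\cite{Gro}, in the form used in \cite{Efr}, for all large $n$ there are vectors $u_1,v_1,\dots,u_K,v_K\in(\ZZ/35\ZZ)^n$ with $K\ge\exp(c'(\log n)^2/\log\log n)$ such that
\[
\ip{u_i,v_i}=0,\qquad\ip{u_j,v_i}\in\{1,15,21\}\quad\text{for }i\ne j.
\]
Here $c'>0$ is an absolute constant.

\subsection{The code}
In $\FF_{71}$ the element $2$ has order $35$, and $2^{15}=37$, $2^{21}=25$. The polynomial
\[
P(t)=1-11t^3+t^4
\]
vanishes at $2$, $37$, and $25$, since the pairs $(t^3,t^4)$ at these points are $(8,16)$, $(30,45)$, and $(5,54)$. Also $P(1)=-9\ne0$. For $J\subset[K]$ and $z\in(\ZZ/35\ZZ)^n$, let $C_J(z)=\sum_{j\in J}2^{\ip{u_j,z}}\in\FF_{71}$. Then
\begin{equation}\label{eq:decode}
C_J(z)-11C_J(z+3v_i)+C_J(z+4v_i)=\sum_{j\in J}2^{\ip{u_j,z}}P(2^{\ip{u_j,v_i}}),
\end{equation}
which is nonzero if $i\in J$ and zero otherwise.

Let $\chi(t)=e^{2\pi\sqrt{-1}\,t/71}$ and $\gamma=1-\cos(2\pi/71)$. Let $Q=6C_0n+1$, where $C_0$ is a large absolute integer constant, and take $n$ maximal with $q:=Q^n\le\sqrt N$. Thus $n\asymp\log N/\log\log N$. For $w\in\ZZ/q\ZZ$, let $z(w)$ be the vector of base $Q$ digits of $w$, reduced modulo $35$. Let $d_i$ be the integer whose base $Q$ digits are the coordinates of $v_i$, taken in $\{0,\dots,34\}$. For all but a proportion $136n/Q\le\gamma/8$ of the values of $w$, adding $3d_i$ or $4d_i$ produces no carries. For these $w$ we have $z(w+3d_i)=z(w)+3v_i$ and $z(w+4d_i)=z(w)+4v_i$.

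Since $q$ is coprime to $6$, we may define functions on $\ZZ/q\ZZ$ by
\[
g_1(w)=\chi\bigl(C_J(z(w))\bigr),\quad g_2(2w)=\chi\bigl(-11C_J(z(w))\bigr),\quad g_3(3w)=\chi\bigl(C_J(z(w))\bigr).
\]
Choose $a_i\in[q]$ with $a_i\equiv-6d_i\pmod q$. If $w=a_i+b$, then $a_i+2b=2(w+3d_i)$ and $a_i+3b=3(w+4d_i)$ in $\ZZ/q\ZZ$. By \eqref{eq:decode}, the real part of
\[
\EE_{b\in\ZZ/q\ZZ}\,g_1(a_i+b)g_2(a_i+2b)g_3(a_i+3b)
\]
is at least $1-\gamma/4$ if $i\notin J$, and at most $1-3\gamma/4$ if $i\in J$.

Let $\epsilon_1,\dots,\epsilon_K$ be independent random signs, and take $J=\{i:\epsilon_i=-1\}$. The sum of these real parts, weighted by the $\epsilon_i$, then has expectation at least $\gamma K/4$. Splitting each $g_j$ into its at most $71$ level sets, we conclude that
\begin{equation}\label{eq:shatter}
\EE\sup_{A}\Bigl|\sum_{i=1}^K\epsilon_iF_A(a_i)\Bigr|\gtrsim K,\qquad F_A(a):=\EE_{b\in\ZZ/q\ZZ}\prod_{j=1}^3\mathbf 1_{A_j}(a+jb),
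\end{equation}
where $A=(A_1,A_2,A_3)$ runs over triples of subsets of $\ZZ/q\ZZ$.

\subsection{Completing the proof of Theorem~\ref{thm:hull}}
It remains to realize $F_A$ as a gradient. Put $b_0=\lfloor N/(10k)\rfloor$ and $\lambda=\lfloor b_0/(10k)\rfloor$, and consider the disjoint intervals
\[
I_1=[b_0,b_0+\lambda],\qquad I_j=[jb_0-kq,\,j(b_0+\lambda)]\quad(2\le j\le k-1).
\]
Let $f$ be the indicator function of the set that consists of the integers in $I_j$ with residue in $A_j$, for $j\le3$, and of all the integers in $I_j$, for $j\ge4$.

Let $a\in[q]$, and consider a progression that contributes to $\nabla T_k(f)(a)$. One of its terms is $a$, and the others lie in the support of $f$. All its terms lie in $[1,N/2)$, so it is a progression of integers even when $\Omega=\ZZ/N\ZZ$. As $a$ lies to the left of the support, it is an endpoint. Up to reversal, the progression is therefore $a,a+b,\dots,a+(k-1)b$ with $b>0$. If $a+b$ were in $I_j$ for some $j\ge2$, then the last term would lie to the right of $I_{k-1}$. So $a+b\in I_1$. Conversely, $a+b\in I_1$ implies $a+jb\in I_j$ for all $1\le j\le k-1$. Hence
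\[
\frac1N\nabla T_k(f)(a)=\frac{2\lambda}NF_A(a)+O(N^{-1/2})\qquad\text{for all }a\in[q].
\]
Now let $S$ be as in the theorem; we may assume that it is finite. Since $\lambda\asymp N$, the estimate \eqref{eq:shatter} and the bound for small sets give
\[
K\lesssim\EE\max_{s\in S}\Bigl|\sum_{i=1}^K\epsilon_is(a_i)\Bigr|\le C\sqrt{2K\log(2|S|)}.
\]
Thus $\log(2|S|)\gtrsim K/C^2$. Since $\log n\sim\log\log N$, the theorem follows. \qed

\end{document}
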